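\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathcal{C}} \def\eps{\epsilon} \def\Om{\Omega}

\begin{document}

\begin{center}
{\bf\Large Smooth threshold solutions for critical collapse\\ in 2+1 dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that locally naked singularities form from $C^\infty$ circularly symmetric data in 2+1 gravity with a negative cosmological constant and a massless scalar field. Without assuming self-similarity, we show that every such singularity lies on the threshold between regular evolution and trapping, and that its Garfinkle parameter, defined as a logarithmic average on the past light cone, is $c^2=1$. A perturbation of energy $h$ supported outside this cone creates an apparent horizon of mass $h^{2/3+o(1)}$.
\end{abstract}

\section{Introduction}

Simulations of scalar field collapse in 2+1 dimensions with $\Lambda<0$ \cite{PC,HO} show critical behaviour of the kind discovered by Choptuik \cite{chop}. Inside the past light cone of the singularity, the threshold solution is close to one of Garfinkle's continuously self-similar (CSS) solutions \cite{gar}. These have $\Lambda=0$, and $\phi=-c\ln r$ on the cone. Cl\'ement and Fabbri \cite{CF} found quasi-CSS solutions with $\Lambda<0$ and the same field on the cone, but with no regular centre. From linear perturbations, with a boundary condition whose ambiguity they pointed out, they obtained $c^2\simeq1$ and a horizon radius exponent $2/5$. Analyticity of the Garfinkle solutions at the cone requires instead $c^2=1-1/(2n)$ with $n$ an integer \cite{gar,GG}. Ja\l mu\.zna, Gundlach and Chmaj \cite{JGC} modelled their simulations by the $n=4$ solution joined to a ``null continuation''. This model is only $C^3$, and they conjectured that it approximates an analytic critical solution.

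Rigorous results are recent. Cicortas \cite{Cic} proved a mass gap, and showed that locally naked singularities are unstable to trapping. Cicortas and Rodnianski \cite{CR} constructed, for each $n\ge4$, a locally naked singularity on the threshold of collapse. Their data are $C^3$. They saw no obstruction to higher regularity, and noted that the simulations suggest $C^\infty$ data for $n=4$.

In this paper we treat the smooth case. We first generalize the quasi-CSS solutions to an arbitrary field on the light cone, and use the resulting estimates to construct locally naked singularities from $C^\infty$ data. We then study nonlinear perturbations, obtain the radius of the apparent horizon, and show that every smooth locally naked singularity is a threshold solution. Finally we prove that all of them satisfy $\int_x r\phi_{,r}^2\,dr\sim\ln(1/x)$ on the light cone. Thus smoothness forces $c^2=1$ and excludes every finite $n$. This also fixes the horizon exponent.

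\section{Quasi-CSS solutions and null continuations}

We choose units in which $\Lambda=-1$. For $ds^2=e^{2\sigma}du\,dv-r^2d\theta^2$ and $\phi=\phi(u,v)$, the field equations are
\begin{equation}\label{ein}
\begin{gathered}
2r_{,uv}=-re^{2\sigma},\qquad 2\sigma_{,uv}=-\tfrac12e^{2\sigma}-\phi_{,u}\phi_{,v},\qquad (r\phi_{,u})_{,v}+(r\phi_{,v})_{,u}=0,\\
(e^{-2\sigma}r_{,u})_{,u}=-e^{-2\sigma}r\phi_{,u}^2,\qquad (e^{-2\sigma}r_{,v})_{,v}=-e^{-2\sigma}r\phi_{,v}^2 .
\end{gathered}
\end{equation}
Let $x$ be any label for the outgoing cones which increases towards the past, and put
\[
\nu=r_{,x},\quad \lambda=r_{,v},\quad \kappa=-\frac{e^{2\sigma}}{4r_{,u}},\quad M=r^2-\frac{\lambda}{\kappa},\quad \chi=\sqrt r\,\phi_{,x},\quad \psi=\sqrt r\,\phi_{,v}.
\]
Throughout $\nu>0$, so a circle is trapped when $\lambda<0$. The mass function $M$ reduces in vacuum to the BTZ mass \cite{BTZ}, and equals $-1$ at a regular centre. Equations (\ref{ein}) become
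\begin{gather}
r_{,v}=\lambda=\kappa(r^2-M),\quad \nu_{,v}=2r\kappa\nu,\quad M_{,v}=\frac{\psi^2}{\kappa},\quad \chi_{,v}=-\frac{\nu\psi}{2r},\label{ev}\\
(\ln\kappa)_{,x}=\frac{\chi^2}{\nu},\qquad \psi_{,x}=-\frac{\lambda\chi}{2r},\label{ex}\\
r_{,x}=\nu,\qquad M_{,x}=(r^2-M)\frac{\chi^2}{\nu}.\label{con}
\end{gather}
These imply $\lambda_{,x}=2r\kappa\nu$ and the equation for $\sigma_{,uv}$. Moving inwards along an ingoing ray, $\kappa$ and $\lambda$ decrease, while
\[
W\equiv-\kappa M=\lambda-r^2\kappa
\]
increases. The mass decreases inwards as long as $\lambda>0$. At a regular centre $\kappa$, $\lambda$ and $W$ take a common value $w(v)$.

Initial data are given on an outgoing cone $\C$ ($u=u_0$) with a regular vertex. We normalize $v$ by $\kappa=1$ on $\C$, and $u$ by $u=v$ at the centre. The free datum is $d(v)=\psi|_\C$. Then $\kappa\le1$, and in an untrapped solution the equation for $\nu$ gives
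\begin{equation}\label{ru}
w(u)\le -r_{,u}\le w(u)\,e^{2r(v-u)} .
\end{equation}
By a \emph{smooth locally naked singularity} we mean a $C^\infty$ solution on $u_0\le u\le v\le b$, $u<0$, for some $b>0$, which has a regular centre, has $\lambda>0$ everywhere, and has no regular extension to $u=v=0$. We are free to decrease $b$.

Apart from local existence and uniqueness for the characteristic problem, we need one result on these equations. It is the \emph{mass gap} \cite[Theorem 1.2]{Cic}, where the mass is denoted $m=M+1$: \emph{if $C^k$ data, $k\ge2$, on an outgoing cone issuing from a regular centre have $M<0$ at some $v=v_1$, their development is $C^k$ up to the centre throughout $v\le v_1$.} Such a development has no trapped circles, since $\lambda\ge W>0$.

The quasi-CSS solutions of \cite{CF} are those for which $\sigma$, $(-u)^{-\alpha}r$ and $\phi+c\alpha\ln(-u)$ depend only on $uv$, with $\alpha=1/(1+c^2)$. On their light cone $v=0$,
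\begin{equation}\label{css}
\phi=-c\ln r,\qquad \kappa\propto r^{c^2},\qquad M=c^2r^2/(2+c^2).
\end{equation}
We now allow an arbitrary field on the cone. As in the scattering construction of \cite{CR}, we prescribe the ingoing radiation at late times and solve towards $\C$.

Consider an ingoing ray $v=v_0$ and choose $x=r$ on it. Let $x$ range from $x_0$ on $\C$ down to some $x_*\ge0$, the value $x=0$ being excluded. Denote by $\chi_0$, $M_0$ and $K$ the values of $\chi$, $M$ and $\kappa$ on this ray, and assume
\begin{equation}\label{hyp}
|M_0|\le x^2 .
\end{equation}
If $\psi(x_*,v)=f(v)$ is prescribed, (\ref{ex}) integrates to
\begin{equation}\label{int}
\kappa=\exp\Big(-\int_x^{x_0}\frac{\chi^2}{\nu}\,dx'\Big),\qquad \psi=f-\int_{x_*}^x\frac{\lambda\chi}{2r}\,dx',
\end{equation}
with $\lambda=\kappa(r^2-M)$. Then (\ref{ev}) is an ordinary differential equation in $v$ for the four functions $r,\nu,M,\chi$ of $x$.

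Its solutions solve the field equations. They are smooth in $x$, because $\kappa$ and $\psi$ have one more $x$-derivative than the unknowns and enter (\ref{ev}) as parameters. The quantities $A_1=r_{,x}-\nu$ and $A_2=M_{,x}-(r^2-M)\chi^2/\nu$ obey
\[
A_{2,v}=0,\qquad A_{1,v}=\kappa(2rA_1-A_2),
\]
so (\ref{con}) is propagated. Lastly, the form $d\phi=(\chi\,dx+\psi\,dv)/\sqrt r$ is closed.

The point is to solve this equation uniformly in $x_*$ and $\chi_0$. Fix $0<\eps\le1/2$ and $R\ge\max(1,x_0)$, and define
\[
y=(xK/R)^\eps\le1,\qquad \Om=\sqrt x\,y,\qquad \mu=1/x+\chi_0^2 .
\]
A star will denote the value at $x_*$. We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for bounds in both directions. Unless stated otherwise, $C$ depends only on $\eps$ and $R$. Since $y'=\eps y\mu$, the weights $y$ and $\Om$ increase with $x$, and
\begin{equation}\label{wt}
\int_{x_*}^xy^k\mu\,dx'\lesssim y^k\quad(k=1,2),\qquad \int_x^{x_0}\mu\,dx'\lesssim\frac1y,\qquad xK\lesssim y^2 .
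\end{equation}
We take as unknown
\[
Z=\left(\frac{r-x}{\Om^2},\ \frac{\nu-1}{y^2},\ \frac{K(M-M_0)}{\Om^2},\ \frac{x(\chi-\chi_0)}{\Om}\right),\qquad Z(v_0)=0,
\]
in the space of bounded continuous functions of $x$ with the supremum norm.

In the complex ball $\|Z\|<1/2$ we have $|r|\asymp x$, $|\nu|\asymp1$, $|\chi|^2+|\chi|/\sqrt x\lesssim\mu$, and $|\chi^2/\nu-\chi_0^2|\lesssim\|Z\|\,y\mu$. Hence (\ref{hyp})--(\ref{wt}) give, in turn,
\begin{equation}\label{ball}
\Big|\ln\frac\kappa K\Big|\lesssim\|Z\|,\qquad |\lambda|\lesssim\Om^2,\qquad \int_{x_*}^x\Big|\frac{\lambda\chi}{r}\Big|\,dx'\lesssim\Om y .
\end{equation}
Put $f=\Om_*\hat f$, with $f=\hat f=0$ if $x_*=0$. Then $|\psi|\lesssim\Om(|\hat f|+y)$, and the four components of $Z_{,v}$ are bounded by constants times $1$, $1$, $(1+|\hat f|)^2$ and $1+|\hat f|$. The system therefore has the form
\[
Z_{,v}=F_0(Z)+\hat fF_1(Z)+\hat f^2F_2(Z),
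\]
where the $F_i$ are holomorphic and bounded on the ball. By Cauchy's estimates all their derivatives are bounded on $\|Z\|\le1/4$.

It follows that there is $\delta_0(\eps,R)>0$ with the following property. On any interval $J\ni v_0$ with $|J|+\int_J\hat f^2dv\le\delta_0$, the solution exists and
\begin{equation}\label{Z}
\|Z\|\le C\Big(|J|+\int_J\hat f^2dv\Big)\le\frac18 .
\end{equation}
Moreover, \emph{the $C^k(J)$ norm of the induced datum $d=\psi(x_0,\cdot)$ is bounded in terms of $k$, $\eps$, $R$ and the $C^k(J)$ norm of $\hat f$ only.}

Call the ray $v=0$ a \emph{singular cone} if $x=r$ covers $(0,x_0]$ on it and $0\le M_0<x^2$. Then $\lambda(x,0)\to0$ as $x\to0$, so that $\lambda(x,0)$ equals
\begin{equation}\label{lam0}
\lambda_0(x)=2\int_0^xx'K\,dx'\le x^2K .
\end{equation}
Taking $x_*=0$ and $\eps=1/2$, we obtain a solution $Z^0$ on an interval around $v=0$, with
\begin{equation}\label{null}
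r^0\asymp x,\qquad \kappa^0\asymp K,\qquad 0<\lambda^0\lesssim x^2K,\qquad |\psi^0|\lesssim x^{3/2}K .
\end{equation}
Here $\lambda^0>0$ because it increases with $x$ from zero. Borrowing the term of \cite{JGC}, we call this the \emph{null continuation} of the cone. It ends on a null line $r=0$. Its datum $d^0$ is analytic in $v$, since the equation for $Z^0$ is holomorphic and autonomous. The bound $\|Z^0\|\le1/8$ persists for smaller $\eps$, for which the weights are larger.

\section{Smooth solutions with a regular centre}

We now build a smooth locally naked singularity from an infinite sequence of ingoing pulses. Each pulse is prescribed on a late outgoing cone, where it brings $M$ closer to zero without changing its sign. The mass gap then takes care of the centre, and (\ref{Z}) carries the pulse back to $\C$.

Take $\eps=1/3$ and $R=1$. For a small $b>0$ put $\ell_j=b/j^2$ and $v_j=-\sum_{i\ge j}\ell_i$, $j\ge1$. The vertex $u_0<v_1$ will be close to $v_1$. On $\C$ we have $r_{,v}\le1+r^2$, so $r\le1$ for $v\le b$.

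Suppose that $d$ has been defined on $[u_0,v_j]$, with a regular development, and that there is an outgoing cone $u_j$ such that
\begin{equation}\label{ind}
\psi(u_j,v)=0\ \text{ for $v$ near $v_j$},\qquad \frac18\le-\frac{M}{r^2}\le\frac38\ \text{ at }(u_j,v_j).
\end{equation}
This development is untrapped. Let $L_j$ be the value of $r^2\kappa$ at $(u_j,v_j)$. For $j=1$ we take $u_1=u_0$, and for $d$ a bump function supported in $(u_0,v_1)$. As $M(u_0,v_1)=-1+\int d^2\,dv$, its amplitude can be chosen to give $M=-r^2/4$ there. Choosing $u_0$ close to $v_1$ makes $L_1$ as small as we wish.

Set $x=r$ on the ray $v_j$, and let $x_j$ label the cone $u_j$. Since $M=-1$ at the centre, there is a largest $x_*<x_j$ with $M_0(x_*)=-x_*^2$. We take the corresponding cone as $u_{j+1}$. Condition (\ref{hyp}) holds on $[x_*,x_0]$, because $M_0$ increases with $x$ and $\lambda>0$. Put $L_*=x_*^2K_*$. At $x_*$ we have $\lambda=2L_*$ and $W=L_*$, so the monotonicity of $\lambda$ and $W$ gives
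\begin{equation}\label{L}
\tfrac18L_j\le L_*\le\tfrac{11}{16}L_j .
\end{equation}
In particular $x_j\asymp x_*$ and $K(x_j)\asymp K_*$. Note also that $y_*=L_*/\Om_*^2\le L_j^{1/6}$.

On $[v_j,v_{j+1}]$ we solve the system of Section 2 with
\[
f=\zeta(v)\,I(Z)+\Pi(v),\qquad I(Z)=\int_{x_*}^{x_j}\frac{\lambda\chi}{2r}\,dx .
\]
Here $\zeta$ and $\Pi$ are fixed smooth profiles, rescaled to this interval. The cutoff $\zeta$ equals $1$ near $v_j$ and vanishes on the second half of the interval. The pulse $\Pi$ is supported in the interior of the second half, and is normalized by $\int\Pi^2dv=\frac34L_*$. Near $v_j$ this prescription reads $\psi(x_j,v)=0$. By (\ref{ind}) and uniqueness, the new datum therefore continues the old one smoothly.

By (\ref{ball}), $I/(\Om_*y_*)$ is a bounded holomorphic function of $Z$. So the argument leading to (\ref{Z}) applies with the two inputs $y_*\zeta$ and $\Pi/\Om_*$ in place of $\hat f$. Their squared $L^2$ norms are $O(y_*)$, and their $k$th derivatives are
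\begin{equation}\label{inp}
O\big(y_*^{1/2}\ell_j^{-k-1/2}\big).
\end{equation}
Thus $\|Z\|\lesssim\ell_j+y_*$ and $\int(\zeta I)^2dv\lesssim\Om_*^2y_*^2=L_*y_*$. Integrating $M_{,v}=f^2/\kappa$, we find at $(u_{j+1},v_{j+1})$
\[
-M/r^2=\tfrac14+O(\ell_j+y_*),\qquad L_{j+1}=L_*\big(1+O(\ell_j+y_*)\big).
\]
If $b$ and $L_1$ are small enough, (\ref{ind}) holds for $j+1$, and $L_{j+1}\le\frac34L_j$. The mass gap on the cone $u_{j+1}$ shows that the development is regular up to $v_{j+1}$. This completes the induction. As $y_*$ decays exponentially in $j$, the quantities (\ref{inp}) are bounded in $j$ for each $k$. Hence all derivatives of $d$ are bounded on $[u_0,0)$.

To cross $v=0$, let $d_j$ agree with $d$ up to $v_j$, and continue it to $v=b$ by the condition $\psi(u_j,v)=0$. This is the system of Section 2 with $x_*=x_j$ and $f=0$. The mass stays constant and negative on the cone $u_j$, so $d_j$ has a regular, untrapped development. The $d_j$ are uniformly bounded in every $C^k[u_0,b]$, and a subsequence converges in $C^\infty$ to a datum $d_\infty$.

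Fix $\bar u<0$ and $v_i>\bar u$. The developments of the $d_j$, $j\ge i$, coincide for $v\le v_i$. On the rectangle $[u_0,\bar u]\times[v_i,b]$ they satisfy $r\ge r(\bar u,v_i)>0$ and $0<\lambda\le2$, and $-r_{,u}$ is bounded above and below by (\ref{ru}). So $(\chi,\psi)$ solve a linear Goursat problem with uniformly bounded coefficients and data. They are therefore uniformly bounded, and $\kappa$ is bounded below. Differentiating the equations gives uniform bounds on all derivatives in the same way.

This has two consequences. First, $u_j\to0$, for otherwise $L_j$ would be bounded below. Second, the development of $d_\infty$ is smooth for all $u<0$, $v\le b$, with $\lambda\ge0$. In fact $\lambda>0$, since $\lambda_{,u}<0$. By (\ref{ru}), $r(u_j,v_j)\to0$, and so for each $u<0$
\[
M(u,0)=\lim_{j\to\infty}M(u,v_j)\ge\lim_{j\to\infty}M(u_j,v_j)=0 .
\]
A regular centre at $u=v=0$ would require $M\to-1$. We have proved:

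\medskip\noindent
{\bf Result 1.} \emph{There exist $C^\infty$ data, vacuum near the vertex of $\C$, whose development is a smooth locally naked singularity.}

\section{Perturbations}

Consider any singular cone $v=0$ and its null continuation $Z^0$. We compare it with a solution $Z$ having datum $d=d^0+g$, on $x\ge x_*>0$ and on an interval $J$ within the domain of $Z^0$, with $|J|\le1$. The weights are those of the cone $v=0$, with any $\eps\le1/2$. We again use (\ref{ev}), but now with $\psi=d+\int_x^{x_0}(\lambda\chi/2r)\,dx'$. The solution exists as long as $Z$ stays inside the ball.

Denote by $\Delta$ the difference between the two solutions, and put
\[
D(v)=\sup_{x\ge x_*}\Om\,|Z-Z^0| .
\]
Explicitly,
\[
|\Delta r|\le D\Om,\qquad |\Delta\nu|\le Dy/\sqrt x,\qquad K|\Delta M|\le D\Om,\qquad |\Delta\chi|\le D/x .
\]
While $D\le\Om_*/4$ we have $\|Z\|\le3/8$, so that (\ref{ball}) applies. Then $|\Delta(\chi^2/\nu)|\lesssim D\mu/\sqrt x$, and (\ref{wt}) yields successively
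\[
|\Delta\ln\kappa|\lesssim D/\Om,\qquad |\Delta\lambda|\lesssim D\Om,\qquad |\Delta(\lambda\chi/r)|\lesssim Dy\mu .
\]
Integrating the last bound,
\begin{equation}\label{dpsi}
|\Delta\psi-g|\lesssim D .
\end{equation}
Using $|\psi^0|\lesssim\Om y$, the right-hand sides of (\ref{ev}), with the weights appearing in $D$, satisfy
\begin{gather*}
\frac{|\Delta\lambda|}{\Om}+\frac{\Om}{y^2}|\Delta(r\kappa\nu)|\lesssim D,\qquad x\Big|\Delta\frac{\nu\psi}{r}\Big|\lesssim D+|\Delta\psi|,\\
\frac K\Om\Big|\Delta\frac{\psi^2}{\kappa}\Big|\lesssim D+|\Delta\psi|+\frac{|\Delta\psi|^2}{\Om}.
\end{gather*}
So $D$ grows at a rate at most $C(D+|g|+g^2/\Om_*)$, in either direction of $v$. Let $v_0$ be an endpoint of $J$, and $h=\int_Jg^2dv$. Gronwall's inequality gives
\begin{equation}\label{D}
D\lesssim D(v_0)+|J|^{1/2}h^{1/2}+h/\Om_* .
\end{equation}
If $D(v_0)+h^{1/2}\le\eta\,\Om_*$, with $\eta(\eps,R)$ small, this improves the assumption $D\le\Om_*/4$. The solution then exists, and obeys (\ref{D}), on all of $J$.

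Now let the two solutions agree on $v=0$, and define the energy of the perturbation by
\[
h(v)=\Big|\int_0^vg^2\,dv'\Big| .
\]
We call \emph{wave zone} the set where $|v|\le\delta$ and $h(v)\le\eta^2\Om(x)^2$, with $\delta(\eps,R)$ small. In this zone $r\asymp x$, $\nu\asymp1$, $\kappa\asymp K$ and $D\lesssim h^{1/2}$. By (\ref{dpsi}), the $L^2$ norm of $\Delta\psi-g$ between $0$ and $v$ is at most $C\delta^{1/2}h^{1/2}\le h^{1/2}/2$. Combining this with (\ref{null}) and $M_{,v}=\psi^2/\kappa$, we get
\begin{equation}\label{mass}
C^{-1}h-Cx^3K^2\le K\,|M(x,v)-M_0(x)|\le Ch+Cx^3K^2,
\end{equation}
where $M-M_0$ has the sign of $v$.

Take $\eps=1/4$. For small $h>0$ and a large constant $A$, define $\hat x(v)$ by
\[
\hat x^2K(\hat x)=h/A .
\]
Since $x^2K/\Om^2\to0$ as $x\to0$, we have $h/\Om(\hat x)^2\to0$ as $h\to0$. So all points with $x\ge\hat x$ are in the wave zone. At $\hat x$, the terms $KM_0$, $r^2\kappa$ and $x^3K^2$ are all $O(h/A)$. Fixing $A$ large enough, we conclude from (\ref{mass}) that at $(\hat x,v)$
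\begin{equation}\label{key}
\lambda\asymp W\asymp h\quad(v<0),\qquad -\lambda\asymp h\quad(v>0).
\end{equation}

\section{Black hole formation}

We characterize black hole formation locally, by the appearance of trapped circles. That perturbations outside the light cone produce them was shown in \cite{Cic}, following Christodoulou \cite{Chr}. Our estimates also give the size of the horizon.

For $0<v\le\delta$ and small $h(v)>0$, the circle $(\hat x,v)$ is trapped by (\ref{key}). Further out on the same ray,
\[
\lambda(x,v)-\lambda(\hat x,v)=\int_{\hat x}^x2r\kappa\nu\,dx'\asymp\lambda_0(x)-\lambda_0(\hat x),
\]
and $\lambda_0(\hat x)\le h/A$ by (\ref{lam0}). Hence $\lambda$ has exactly one zero $x_{AH}$ on the ray. Since $|r/x-1|\le y^2$, its radius satisfies
\begin{equation}\label{AH}
\lambda_0(x_{AH})\asymp h,\qquad r_{AH}/x_{AH}\to1\quad(h\to0).
\end{equation}
If $g$ does not vanish identically on an interval $[0,v]$, then $h$ takes arbitrarily small positive values on it. So \emph{on $0\le v\le\delta$ the null continuation is the only untrapped exterior of a singular cone.} In particular the quasi-CSS solutions are, there, the null continuations of (\ref{css}). For them (\ref{AH}) reads
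\begin{equation}\label{AHc}
r_{AH}\asymp h^{1/(2+c^2)} .
\end{equation}
The exponent is $1/k$ for the static mode $k=c^2+2$ of \cite{CF}. For $c^2=7/8$ it gives the mass exponent $16/23$ predicted in \cite{JGC}.

Consider now an arbitrary smooth locally naked singularity, with $b\le\delta$. Its cone $v=0$ is singular in our sense. Indeed $r(u,0)\to0$ by (\ref{ru}), and $M<r^2$ because $\lambda>0$. If $M(u,0)$ were negative for some $u$, it would remain so for small $v>0$, and the mass gap would make $u=v=0$ regular. It follows that
\begin{equation}\label{flat}
g=d-d^0=0\qquad\text{for }0\le v\le b .
\end{equation}
On the other hand $h(v)>0$ for $v<0$. Otherwise the solution would equal the null continuation on $[v,0]$, and the ray $v$ would not reach the centre at $u=v$. Since $W\le w\le\lambda$ on each ray, (\ref{key}) gives
\begin{equation}\label{wh}
w(v)\asymp h(v)\qquad(v\to0^-).
\end{equation}
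As $d^0$ is analytic, these facts also show that $d$ cannot be analytic at $v=0$.

Smoothness enters through the Gagliardo--Nirenberg interpolation inequality. For a fixed smooth function $F$ on $[-\delta,b]$, any $k$ and any $0<a<1$,
\begin{equation}\label{GN}
\|F\|_{C^k[v,b]}\le C_{F,k,a}\,\|F\|_{L^2[v,b]}^{1-a}\qquad(-\delta\le v\le0).
\end{equation}

We use it first to perturb the singularity away. As in \cite{CR}, the aim is to make $M$ negative on a late outgoing cone. Let $p<0$ be small, and put
\[
h_p=h(p),\qquad \omega=\tau h_p\big/\max_{[p,0]}g^2,
\]
where $\tau>0$ is a small constant. Choose a smooth cutoff $0\le\xi\le1$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $d_p=d$ for $v\le p$, and
\[
d_p=d^0+\xi\big((v-p)/\omega\big)\,g\qquad\text{on }J=[p,b].
\]
Then $\int_J(d_p-d^0)^2dv\le\tau h_p$.

Take $x_*=\hat x(p)$. Applying (\ref{D}) to the original solution on $[p,0]$ gives $D(p)=o(h_p^{1/2})$. Applying it to the new solution on $J$, and using (\ref{dpsi}) and (\ref{null}), we get
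\[
\int_J\psi(x_*,v)^2dv\lesssim(\tau+o(1))\,h_p .
\]
But $-K_*M(x_*,p)\asymp h_p$ by (\ref{key}). For small $\tau$ the mass therefore stays negative on the cone $x_*$ up to $v=b$. By the mass gap, the development of $d_p$ is regular and untrapped.

It remains to check that $d_p\to d$. By (\ref{flat}) and (\ref{GN}), $\|g\|_{C^k[p,b]}=O(h_p^{1/2-a})$ for every $a>0$, whence $1/\omega=O(h_p^{-2a})$. Thus $\|d_p-d\|_{C^k}=O(h_p^{1/2-(2k+1)a})$, which tends to zero if $a$ is small. For $p\ge0$ we set $d_p=d+p\,g_1$, where $g_1\ne0$ is any smooth function supported in $[0,b]$. Altogether:

\medskip\noindent
{\bf Result 2.} \emph{For $b$ small, every smooth locally naked singularity is the member $p=0$ of a family of data $d_p$, continuous in the $C^\infty$ topology, whose developments are regular and untrapped for $p<0$ and contain trapped circles for $p>0$. Its exterior is the null continuation of its past light cone, and its data are not analytic.}

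\section{The critical exponent}

To make (\ref{AH}) explicit we need the function
\[
K(x)=\exp\Big(-\int_x^{x_0}r\phi_{,r}^2\,dr\Big),
\]
which is proportional to $x^{c^2}$ in the self-similar case. We shall determine its exponent for every smooth locally naked singularity. In this section constants may depend on the solution.

At the centre $e^{2\sigma}=4w^2$, so the proper time remaining before the singularity is $2T$, where $T(v)=\int_v^0w\,dv'$. By (\ref{wh}), $T\asymp H\equiv\int_v^0h\,dv'$. By (\ref{flat}), $H$ extends smoothly by zero to $v\ge0$. As $H$ is monotone, (\ref{GN}) gives $h=-H'\lesssim H^{1-a}$ for every $a>0$. Also $H\le|v|h$. Hence
\begin{equation}\label{wT}
T\lesssim w,\qquad w=T^{1+o(1)} .
\end{equation}
Integrating (\ref{ru}) along an ingoing ray, we have moreover
\begin{equation}\label{rT}
r(u,v)=\big(T(u)-T(v)\big)\big(1+O(r)\big),\qquad x\sim T(u).
\end{equation}

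We first bound $K$ from below. Fix $\eps<1/2$. For small $x$, choose $v<0$ with $h(v)=\eta^2\Om(x)^2$. This point is in the wave zone, so
\[
K(x)\asymp\kappa(x,v)\ge w(v)\asymp x\,(xK)^{2\eps}.
\]
Since $\eps$ is arbitrary, $K\ge x^{1+o(1)}$. Then $\Om^2\ge x^{1+4\eps+o(1)}$. Choosing $\eps$ small and using (\ref{wT}), we see that for each fixed $q>1$
\begin{equation}\label{zone}
\kappa(x,v)\asymp K(x)\qquad\text{if $x$ is small and }0<T(v)\le x^q .
\end{equation}

For the upper bound we must show that energy does not linger near the centre. Use the null coordinates $s=T(u)$ and $t=T(v)$. Fix $0<\beta<1/10$, let $\rho\to0$, and put
\[
S=\ln(1/\rho),\qquad s_0=\rho^{1-\beta},\qquad t_0=\rho^{1+3\beta}.
\]
We work in the triangle $t_0\le t\le s\le s_0$. From $\lambda_{,x}=2r\kappa\nu$ and $\kappa\le1$ we have $0\le\lambda-w(v)\le r^2$. So (\ref{ru}) and (\ref{wT}) give
\begin{equation}\label{almost}
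r_{,s}=1+O(r),\qquad -r_{,t}=1+O(r\rho^{-4\beta}),
\end{equation}
and both errors are $O(\rho^{1/2})$.

Let $P=\sqrt r\,\phi_{,s}$, $Q=\sqrt r\,\phi_{,t}$ and $E=\ln(\kappa/w(v))$. Then $0\le E\le2S$ for small $\rho$. The two constraints in (\ref{ein}), integrated from the centre, read
\[
\int_t^s\frac{P^2}{r_{,s}}\,ds'=E,\qquad \int_t^s\frac{Q^2}{|r_{,t}|}\,dt'=E+\ln\frac{r_{,s}}{|r_{,t}|}.
\]
Therefore
\begin{equation}\label{flux}
\int_t^sP^2(s',t)\,ds'=E(s,t)+o(1),\qquad \int_t^sQ^2(s,t')\,dt'=E(s,t)+o(1).
\end{equation}

We now select a good outgoing cone. Exchanging the order of integration,
\[
\int_{\rho^{1+\beta}}^{\rho}\frac{ds_1}{s_1^2}\int_{t_0}^{s_1}sP^2(s,t_0)\,ds\le\int_{t_0}^{\rho}P^2(s,t_0)\,ds\le3S .
\]
The measure $ds_1/s_1$ gives the interval $[\rho^{1+\beta},\rho]$ the length $\beta S$. So it contains a point $s_1$ with
\begin{equation}\label{good}
\int_{t_0}^{s_1}sP^2(s,t_0)\,ds\le3s_1/\beta .
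\end{equation}

The wave equation implies a dilation identity of Morawetz type \cite{Mor},
\begin{multline*}
\partial_t\Big[(s-t_0)P^2+\tfrac12r\phi\phi_{,s}\Big]+\partial_s\Big[(t-t_0)Q^2+\tfrac12r\phi\phi_{,t}\Big]\\
=\big[r-(s-t_0)r_{,s}-(t-t_0)r_{,t}\big]\phi_{,s}\phi_{,t}.
\end{multline*}
By (\ref{rT}) and (\ref{almost}) the right-hand side is $O(\rho^{1/2}|PQ|)$. Integrate over $t_0\le t\le s\le s_1$, after adding a constant to $\phi$ so that $\phi(s_1,t_0)=0$. The centre contributes nothing. The terms containing $\phi$ itself have a favourable sign:
\begin{gather*}
\int_{t_0}^{s_1}r\phi\phi_{,s}\Big|_{t=t_0}ds=-\frac12\int_{t_0}^{s_1} r_{,s}\phi^2ds\le0,\\
\int_{t_0}^{s_1}r\phi\phi_{,t}\Big|_{s=s_1}dt=-\frac12\int_{t_0}^{s_1} r_{,t}\phi^2dt\ge0 .
\end{gather*}
The bulk term is $O(\rho^{1/2}Ss_1)$ by (\ref{flux}). With (\ref{good}) we obtain $\int_{t_0}^{s_1}(t-t_0)Q^2(s_1,t)\,dt\le4s_1/\beta$. Since $t_0/s_1\to0$, this implies
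\begin{equation}\label{near}
\int_{\beta s_1}^{s_1}Q^2(s_1,t)\,dt\le8/\beta^2 .
\end{equation}

For $t\le\beta s_1$ we compare with the cone $s_0$. We have $Q_{,s}=-r_{,t}P/2r$, and $r\ge s/2$ for $s\ge s_1$. The Cauchy--Schwarz inequality and (\ref{flux}) give
\[
|Q(s_1,t)-Q(s_0,t)|^2\le CS/s_1,
\]
where from now on $C$ is a numerical constant, independent of $\beta$. On the cone $s_0$, (\ref{zone}) applies for all $t\le\rho$. So by (\ref{flux}) and (\ref{wT}),
\[
\int_{t_0}^{\beta s_1}Q^2(s_0,t)\,dt=\ln\frac{w|_{t=\beta s_1}}{w|_{t=t_0}}+O(1)\le3\beta S+o(S).
\]
The last two estimates and (\ref{near}) show that $E(s_1,t_0)\le C\beta S+o(S)$.

Finally, (\ref{zone}) applies at $(s_1,t_0)$. On the cone $s_1$ it gives
\[
K\asymp\kappa(s_1,t_0)=w|_{t=t_0}\,e^{E(s_1,t_0)}\le\rho^{1-C\beta+o(1)} .
\]
As $K$ decreases inwards, the same bound holds on the cone $s=\rho^{1+\beta}$, where $x\sim\rho^{1+\beta}$. Since $\beta$ is arbitrary, $K\le x^{1+o(1)}$.

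We conclude that $K=x^{1+o(1)}$, and so $\lambda_0=x^{3+o(1)}$. Together with (\ref{AH}), this proves:

\medskip\noindent
{\bf Result 3.} \emph{On the past light cone of every smooth locally naked singularity,}
\begin{equation}\label{c2}
c^2\equiv\lim_{x\to0}\frac1{\ln(1/x)}\int_x^{x_0}r\phi_{,r}^2\,dr=1 .
\end{equation}
\emph{If a smooth function $g$ supported in $[0,b]$ is added to its datum, then each ray $v$ with $h=\int_0^vg^2dv'$ small and positive meets the apparent horizon at}
\begin{equation}\label{law}
r_{AH}=h^{1/3+o(1)},\qquad M_{AH}=h^{2/3+o(1)},
\end{equation}
\emph{uniformly in $g$ and $v$ as $h\to0$.}
\medskip

The affine parameter along the cone is proportional to $\int K\,dx$, which converges. The Ricci component along the affinely parametrized generators is proportional to $(\phi_{,r}/K)^2$, which is unbounded by (\ref{c2}). So the generators end on a curvature singularity.

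The solutions of \cite{CR} have $-T^{1/(2n)}$ as a regular advanced coordinate, that is $w\asymp T^{1-1/(2n)}$. By (\ref{wT}), none of them has $C^\infty$ data.

For a perturbation of amplitude $p$ and fixed profile, (\ref{law}) gives $r_{AH}=|p|^{2/3+o(1)}$, for either sign of $p$. This horizon is produced by the term $\psi^2$ in $M_{,v}$, which is quadratic in the perturbation. The linear exponent $2/5$ of \cite{CF} concerns a mode which is not localized in $v$, with the radius read off at the AdS boundary. It does not govern perturbations on a fixed interval.

\section{Conclusion}

We have constructed locally naked singularities from $C^\infty$ data, and shown that all such solutions have the same qualitative properties. They lie on the threshold of collapse, their exterior is fixed by their past light cone, and they have $c^2=1$. This last value, suggested in \cite{CF} by a linear argument, follows from smoothness alone. The finite values of $n$ belong to data of finite differentiability, and the analytic critical solution conjectured in \cite{JGC}, if it exists, cannot be locally naked. Since every nonzero perturbation supported in $[0,b]$ produces trapped circles, smooth locally naked singularities have infinite codimension in this sense.

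Our results are local, and involve no condition at the AdS boundary. The law (\ref{law}) is proved for perturbations supported outside the light cone, with their energy as parameter. The mass exponent $2/3$ is compatible with the value $0.68(4)$ measured in \cite{JGC}, but the families used there also change the interior. We have not treated such families, nor the subcritical scaling of the curvature. Also, (\ref{c2}) is an asymptotic statement, and does not exclude a good fit by $n=4$ over a finite range of scales. Relating that range to the limit found here will require a stability analysis inside the cone.

\end{document}
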